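\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathscr X}
\newcommand{\hC}{\widehat C}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\act}{\operatorname{act}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sx}{\mathsf x}

\title[Convergent iterated integrals]{Convergent Iterated Integrals and the de Rham Theorem for Arbitrary Mapping Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen's theorem computes the cohomology of the free loop space of a simply connected manifold from the Hochschild complex of its de Rham algebra. Its versions for other mapping spaces require still more connectivity. We remove these hypotheses by allowing infinite series of Hochschild chains subject to a factorial growth condition. For every finite simplicial pair $(K,L)$ and every smooth map $f\colon N\to M$, we prove that iterated integration is a quasi-isomorphism from the completed Hochschild complex to the de Rham algebra of the space of maps $(|K|,|L|)\to(M,N)$. In particular, Chen's theorem, its equivariant version and the Eilenberg--Moore theorem hold in this form for all manifolds, and every function on the fundamental group is a convergent series of iterated line integrals. For the disk we obtain a model of the relative disk mapping space of Wang and Yuan for all $f$.
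\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

K.-T.~Chen's iterated integrals describe the free loop space $LN$ of a smooth manifold $N$ in terms of the differential graded algebra (dga) $\Omega(N)$. One evaluates a loop at the times $0\le t_1\le\dots\le t_n\le1$, pulls back a Hochschild chain $a_0\otimes\dots\otimes a_n$, and integrates over these times. The resulting cochain map
\begin{equation}\label{chen_eq}
C(\Omega(N))\longrightarrow\Omega(LN)
\end{equation}
is a quasi-isomorphism when $N$ is simply connected and of finite type \cite{Chen77,GJP}.

The required connectivity grows with the dimension of the source. The model of Getzler and Jones \cite{GJ} for the double loop space needs a $2$-connected target. Pirashvili's higher Hochschild complex \cite{Pir} models the maps from a $k$-dimensional complex to a $k$-connected target, by Patras--Thomas \cite{PT} and Ginot--Tradler--Zeinalian \cite{GTZ}. Wang and Yuan \cite{WY} ask for a model, built from $\Omega(M)$ and $\Omega(N)$, of the relative disk mapping space
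\[
\X_{\mathbb D}=\{(\Phi\colon\mathbb D\to M,\ \gamma\colon S^1\to N)\mid \Phi|_{\partial\mathbb D}=f\circ\gamma\}
\]
of a smooth map $f\colon N\to M$. They show that their open-closed Hochschild complex is a model when $N$ is simply connected of finite type and $M$ is either contractible or a $2$-connected rational odd sphere.

None of these complexes can work in general, because they are invariant under quasi-isomorphisms of dgas. The algebra $\Omega(\R P^2)$ is quasi-isomorphic to $\R$, while $L\R P^2$ has two components. This leaves the following question.

\smallskip
\textbf{Question.} \textit{Can iterated integrals of forms on $M$ and $N$ compute the cohomology of such mapping spaces with no assumption on $M$, $N$ and $f$?}
\smallskip

Three observations lead to the answer.
\begin{itemize}
\item[(i)] Infinite series see more than finite sums. Regard $S^2$ as the set of unit imaginary quaternions $q$. The form $\alpha=q^{-1}dq$ descends to $\R P^2$. The series $\sum_n\int\alpha\cdots\alpha$, with $n$ factors in the $n$-th term, equals $1$ on one component of $L\R P^2$ and $-1$ on the other.
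\item[(ii)] The simplex of times has volume $1/n!$, which dictates the growth condition.
\item[(iii)] A chain whose form degree exceeds the number of available time variables by more than $Q$ integrates to zero on every $Q$-dimensional family of maps. No growth condition is needed as this excess tends to infinity.
\end{itemize}

Let $K$ be a finite simplicial set and $L\subset K$ a simplicial subset. Let $\X$ be the space of pairs $\Phi\colon|K|\to M$, $\gamma\colon|L|\to N$ that are smooth on each simplex and satisfy $\Phi|_{|L|}=f\circ\gamma$. It is weakly equivalent to the corresponding space of continuous maps. In Section~\ref{s_complex} we complete the higher Hochschild complex of $(K,L)$ according to (ii) and (iii). The result is a commutative dga $\hC_{K,L}(\Omega(M);\Omega(N))$, which is constructed from the homomorphism of Fr\'echet dgas $f^*\colon\Omega(M)\to\Omega(N)$.

\begin{thm}[Theorem \ref{quasi_thm}]\label{main_thm}
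For every finite simplicial pair $(K,L)$ and every smooth map $f\colon N\to M$, iterated integration converges and defines a quasi-isomorphism of commutative dgas
\[
J\colon\hC_{K,L}(\Omega(M);\Omega(N))\longrightarrow\Omega(\X).
\]
Both sides compute the singular cohomology $H^\bullet(\X;\R)$.
\end{thm}

There is no hypothesis of connectivity, nilpotence, compactness or finite type. All components of $\X$ are treated at once, and no covering space or local system enters the complex.

For the circle the complex is easy to describe. In degree $q$ it is $\hC^q(\Omega(N))=\prod_{g\ge0}\hC^q_g$. Here $\hC^q_g$ consists of the series $\sum_nc_n$ of Hochschild chains $c_n\in\Omega(N)\widehat\otimes\overline{\Omega(N)}{}^{\widehat\otimes n}$ of degree $q$, in which exactly $g$ of the last $n$ entries are functions, and such that
\[
\sum_n\frac{p^{\otimes(n+1)}(c_n)}{n!}<\infty\qquad\text{for every continuous seminorm $p$ on $\Omega(N)$}.
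\]
The differential is the usual one.

\begin{thm}[Section \ref{s_cases}]\label{cases_thm}
The following statements hold for arbitrary manifolds and smooth maps.
\begin{enumerate}
\item The relative disk mapping space has the model $\hC_{K,L}\xrightarrow{\simeq}\Omega(\X_{\mathbb D})$, where $\hC_{K,L}$ is a completion of the normalized complex with terms $\Omega(N)^{\otimes(n+1)}\otimes\Omega(M)^{\otimes\binom n2}$.
\item Chen's map \eqref{chen_eq} extends to a quasi-isomorphism $\hC(\Omega(N))\to\Omega(LN)$. The negative cyclic complex $(\hC(\Omega(N))[[u]],b+uB)$ computes $H^\bullet_{S^1}(LN;\R)$.
\item The completed two-sided bar construction of $\Omega(N_0)\leftarrow\Omega(M)\to\Omega(N_1)$ computes the real cohomology of the homotopy fiber product of $N_0\to M\leftarrow N_1$.
\item The completed bar construction of $\Omega(M)$ computes the real cohomology of the based loop space. In particular, every function $\pi_1(M)\to\R$ has the form $[\gamma]\mapsto\sum_n\int_\gamma c_n$ with $c_n\in\Omega^1(M)^{\widehat\otimes n}$.
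\end{enumerate}
\end{thm}

By Chen's $\pi_1$ theorem \cite{Chen75}, finite sums of iterated integrals see only the torsion-free nilpotent quotients of $\pi_1$. In his survey \cite{Hain01}, Hain stresses that the loop space de Rham theorem fails for most non-simply connected spaces, and he names twisted forms and convergent infinite sums as ways to get beyond nilpotence. Twisted forms give relative Malcev completions \cite{Hain98}, and Miller's exponential iterated integrals, which are particular infinite sums, give relative solvable completions \cite{Miller}. Part (4) reaches the group itself, together with the cohomology of the loop space in all degrees.

Other models for non-simply connected loop spaces insert the fundamental groupoid into the cosimplicial model, following Irie \cite{Wang,RW}, or apply cobar constructions to singular chains \cite{RZ,Riv}. That $\Omega(N)$ retains non-nilpotent information is also known from its twisted modules \cite{CHL,GHLR}. Factorial growth conditions go back to Connes \cite{Connes}. Entire complexes with other weights were used to accommodate the Bismut--Chern character on loop spaces \cite{GJP,GL}. We know of no earlier proof that a completed Hochschild complex of $\Omega(N)$ computes $H^\bullet(LN;\R)$ for all $N$.

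The proof shows that every continuous cycle in the dual of $\hC_{K,L}$ is homologous to a singular cycle of $\X$. Whitney forms and Dupont's contraction \cite{Dupont} turn such a cycle into a family that behaves like the correlation functions of a random map $|K|\to M$. The factorial bound implies that the difference between this map and its Bernstein interpolant is small, though only modulo an exact term. We exploit this by a Koszul contraction of Bochner--Martinelli type, which removes the region where the difference is large. What remains deforms to a current on a finite-dimensional manifold, as in the classical approximation of loop spaces by broken geodesics. The last two steps take the place of the usual spectral sequence comparison.

\begin{rem}
We note the limits of the result.
\begin{enumerate}
\item \textbf{Invariance.} The example of $\R P^2$ shows that $\hC_{K,L}$ cannot be invariant under quasi-isomorphisms of dgas. One may not replace $\Omega(M)$ by a minimal model.
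\item \textbf{Other completions.} The proof uses (iii). We make no claim about completions that also impose a growth condition in the excess.
\item \textbf{Chain models.} The continuous dual of $\hC_{K,L}$ is a Hochschild cochain model for the homology of $\X$ (Theorem \ref{dual_thm}), as proposed for the disk in \cite{WY}. We do not study string topology operations on it.
\end{enumerate}
\end{rem}

The sections are arranged as follows. Section \ref{s_complex} defines the complex, and Section \ref{s_mapping} treats the mapping space and the map $J$. Section \ref{s_families} replaces the dual complex by a complex of bounded families. Section \ref{s_local} contains the main estimate and the localization argument. Section \ref{s_quasi} proves Theorems \ref{main_thm} and \ref{cases_thm}. Appendix \ref{s_dupont} reviews Dupont's contraction and bounds it.

\section{The convergent Hochschild complex}\label{s_complex}

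Coefficients are real. Manifolds are nonempty, second countable and without boundary, and their components have bounded dimension. We fix $f\colon N\to M$, the pair $(K,L)$, and an integer $\mu\ge\max(1,\dim K)$. If $L$ is empty, take $N$ to be a point. We write $I=[0,1]$.

\subsection{Simplicial conventions}
Let $\Delta^n=\{0\le t_1\le\dots\le t_n\le1\}$. The simplicial operators $\theta\colon\Delta^l\to\Delta^n$ are the maps whose coordinates form a nondecreasing sequence chosen from $0,t_1,\dots,t_l,1$. A simplex $x\in K_n$ gives a map $t\mapsto x(t)\in|K|$, and $x(\theta t)=(\theta^*x)(t)$. On $\Omega(\Delta^n)$ we use the norm
\[
\Big\|\sum\alpha_{i_1\dots i_r}dt_{i_1}\cdots dt_{i_r}\Big\|=\sum\sup|\alpha_{i_1\dots i_r}|.
\]
It is submultiplicative, and simplicial operators do not increase it.

For a simplicial cochain complex $E_\bullet$, let $\Tot E$ be the quotient of $\bigoplus_nE_n[n]$ by the degenerate elements, with the differential
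\[
b=(-1)^n\Big(d+\sum_{j=0}^n(-1)^jd_j\Big)\quad\text{on }E_n.
\]
We orient $\Delta^n$ by $dt_1\cdots dt_n$, so that its $j$-th face occurs in $\partial\Delta^n$ with sign $(-1)^{j+1}$. In fiber integrals the fiber variables are written first.

Every $x\in K_n$ is uniquely $\sigma^*y$ with $y$ nondegenerate and $\sigma$ the projection onto a set $\act(x)$ of at most $\mu$ coordinates. For $S\subset K_n$ put $\act(S)=\bigcup_{x\in S}\act(x)$.

\subsection{The higher Hochschild complex}
Let $X^n=M^{K_n\setminus L_n}\times N^{L_n}$. This is the manifold of pairs $\Phi\colon K_n\to M$, $\gamma\colon L_n\to N$ with $\Phi|_{L_n}=f\gamma$, so $X^\bullet$ is cosimplicial. Put $A_x=\Omega(N)$ for $x\in L_n$ and $A_x=\Omega(M)$ otherwise. Then
\[
A_n=\bigotimes_{x\in K_n}A_x\subset\Omega(X^n)
\]
is a simplicial commutative dga. The higher Hochschild complex $C=\Tot A$ is a commutative dga under the shuffle product.

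Choose $o\in N$, and let $\bar A_x$ be the kernel of restriction to $o$ or $f(o)$. A \emph{pure tensor with support} $S\subset K_n$ has homogeneous entries $a_x\in\bar A_x$ for $x\in S$ and entries $1$ elsewhere. The space $A_n$ is the direct sum of the spans of the pure tensors with given support and given degrees. Such a summand is degenerate if and only if $|\act(S)|<n$. The nondegenerate summands therefore satisfy
\begin{equation}\label{nS_eq}
n\le\mu|S|.
\end{equation}

The \emph{excess} of a pure tensor is
\[
\max_{T\subset S}\Big(\sum_{x\in T}\deg a_x-|\act(T)|\Big).
\]
For $Q\ge0$, let $F^Q_n$ be spanned by the pure tensors of excess greater than $Q$. Equivalently, $F^Q_n$ is spanned by the products $\beta''\cdot\theta^*\beta'$, where $\theta\colon\Delta^n\to\Delta^l$ is a simplicial operator and $\beta'\in A_l$ has degree greater than $l+Q$. So $F^Q$ is a simplicial dg ideal.

\subsection{The completion}
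Call a pair $p=(p_M,p_N)$ of continuous seminorms on $\Omega(M)$ and $\Omega(N)$ \emph{admissible} if both are submultiplicative, take the value $1$ at $1$, are additive over the decomposition $A_x=\R\oplus\bigoplus_j\bar A_x^j$, and satisfy $p_N\circ f^*\le p_M$.

Any pair of continuous seminorms is dominated on the ideals $\bar A_x$ by an admissible pair. To see this, take large multiples of submultiplicative $C^r$ seminorms on compact sets, add $p_N\circ f^*$ to $p_M$, restrict to the ideals, and set $p(1)=1$.

We also write $p$ for the projective tensor seminorm on $A_n$. It is submultiplicative and additive over the summands above, and simplicial operators do not increase it.

\begin{defn}
Write $c\in C^q$ as $\sum_nc_n$, with $c_n$ in the nondegenerate summands of $A_n$, and let $c_n^{\le Q}$ be the part of $c_n$ of excess at most $Q$. Put
\[
\|c\|_{p,Q}=\sum_n\frac{p(c_n^{\le Q})}{n!}.
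\]
Let $\hC^q$ be the completion of $C^q$ for these seminorms, where $p$ is admissible and $Q\ge0$. The \emph{convergent Hochschild complex} is $\hC=\hC_{K,L}(\Omega(M);\Omega(N))=\bigoplus_q\hC^q$.
\end{defn}

Each $\hC^q$ is a Fr\'echet space. It does not depend on $o$, because $F^Q$ does not, and because any continuous seminorm with value $1$ at $1$ is dominated by an admissible one.

By \eqref{nS_eq}, a factor $R^{n+|S|}$ can be absorbed into $p$. This gives the following criterion.

\begin{lem}\label{criterion_lem}
A linear functional $\lambda$ on $C^q$ extends continuously to $\hC^q$ if and only if it vanishes on some $F^Q$ and there are constants $c,R$ and continuous seminorms $p'$ such that
\[
|\lambda(\beta)|\le\frac{c\,R^{n+|S|}}{n!}\prod_{x\in S}p'(a_x)
\]
for all pure tensors $\beta\in A_n$ with support $S$.
\end{lem}

The same absorption shows that $b$ is continuous. Indeed, the internal differential has $|S|$ terms, there are $n+1$ faces, and the weight changes by a factor of at most $n$. A shuffle product has $\binom{n+n'}{n}$ terms, so $\|cc'\|_{p,Q}\le\|c\|_{p,Q}\|c'\|_{p,Q}$. Hence $\hC$ is a commutative dga. We write $\hC'$ for its degreewise continuous dual, with differential $\partial\lambda=\lambda\circ b$.

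\section{Mapping spaces and the iterated integral map}\label{s_mapping}

\subsection{The differentiable space structure}
Embed $M$ and $N$ as closed submanifolds of $\R^D$. Put $\widetilde K=K\sqcup L$. For a point or simplex $x$ of $L$, we write $x$ for its copy in $K$ and $x'$ for its copy in the second summand.

Let $\mathscr V$ be the Fr\'echet space of maps $g\colon|\widetilde K|\to\R^D$ that are smooth on each closed simplex. Then $\X\subset\mathscr V$ through $g=(\Phi,\gamma)$. Subsets of $\mathscr V$ are differentiable spaces in Chen's sense \cite{Chen77}: a plot is a family $U\times|\widetilde K|\to\R^D$ that is smooth on the product of $U$ with each simplex.

\subsection{A neighborhood retraction}\label{s_retraction}
The simplicial vector space $\Omega^0(\Delta^\bullet)\otimes\R[L_\bullet]$ is a Kan complex. Multiplication by the coordinate of $\Delta^1$ contracts it. So the simplicial map $x\mapsto1\otimes x$ on $L$ extends to a simplicial map $x\mapsto\sum_{y\in L_n}E_{x,y}\otimes y$ on $K$. The formula
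\[
(E\gamma)(x(t))=\sum_{y\in L_n}E_{x,y}(t)\,\gamma(y(t))
\]
then extends functions from $|L|$ to $|K|$. Since $K$ is finite, there is $c_E\ge1$ with $\sum_y|E_{x,y}|\le c_E$ for all $x$.

Let $r_M\colon O_M\to M$ and $r_N\colon O_N\to N$ be tubular neighborhood retractions. Given $\rho>0$, let $M_\rho$ and $N_\rho$ be the intersections of $M$ and $N$ with the closed ball of radius $\rho$. Make the following choices.
\begin{itemize}
\item Choose $\ve_0>0$ such that $O_M$ contains all points within $2\ve_0$ of $M_\rho$.
\item Using a cutoff function, choose a smooth map $\mathsf h\colon\R^D\times\R^D\to\R^D$ with $|\mathsf h|\le\ve_0/c_E$, such that $\mathsf h(u,u')=f(r_Nu')-u$ on an open neighborhood $O'\subset\R^D\times O_N$ of the graph $\{(f(a),a)\}$.
\item Choose $0<\ve\le\ve_0/2$ such that $(u,u')\in O'$ whenever $|u-f(a)|\le 2\ve$ and $|u'-a|\le2\ve$ for some $a\in N_\rho$.
\end{itemize}
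Let $\mathscr O\subset\mathscr V$ consist of the $(\Phi,\gamma)$ such that $(\Phi|_L,\gamma)$ takes values in $O'$ and $\Phi+E\mathsf h(\Phi|_L,\gamma)$ takes values in $O_M$. It is open in the uniform topology and contains $\X$. The formula
\begin{equation}\label{retraction_eq}
\mathsf r(\Phi,\gamma)=\big(r_M(\Phi+E\mathsf h(\Phi|_L,\gamma)),\ r_N\gamma\big)
\end{equation}
defines a continuous and differentiable retraction $\mathsf r\colon\mathscr O\to\X$. By our choices:
\begin{itemize}
\item[$(*)$] $g\in\mathscr O$ if $g(x)$ is within $2\ve$ of $M_\rho$ for each $x\in|K|$, and for each $x\in|L|$ there is $a\in N_\rho$ with $|g(x)-f(a)|\le2\ve$ and $|g(x')-a|\le2\ve$.
\end{itemize}

\begin{lem}\label{derham_lem}
The de Rham, smooth singular and singular cohomologies of $\X$ agree, and $\X$ is weakly equivalent to the space of continuous pairs $(\Phi,\gamma)$. The same holds for the space $\X_{\mathbb D}$ of smooth pairs.
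\end{lem}

\begin{proof}
The space $\mathscr V$ is separable and its topology is given by Sobolev norms, whose squares are smooth on plots. So $\mathscr O$ has smooth partitions of unity. It also has a basis of convex open sets, on which the Poincar\'e lemma holds. The sheaf-theoretic proof of de Rham's theorem therefore applies to $\mathscr O$, and its conclusion passes to the retract $\X$.

Formula \eqref{retraction_eq} also retracts the continuous analogue of $\mathscr O$ onto the continuous mapping space. A continuous linear map with dense image between metrizable locally convex spaces restricts to a homotopy equivalence over each open subset of the target \cite[Theorem 16]{Palais}. The space $\mathscr V$ is dense in the space of continuous maps, for instance by Bernstein approximation (Section \ref{s_bernstein}). This gives the second claim.

For the disk, use $\mathscr V=C^\infty(\mathbb D,\R^D)\times C^\infty(S^1,\R^D)$ and let $E$ be radial extension times a cutoff function.
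\end{proof}

\subsection{The cochain map $J$}
The evaluation maps
\[
\Ev_n\colon\Delta^n\times\X\to X^n,\qquad (t,\Phi,\gamma)\mapsto\big(\Phi(x(t)),\gamma(y(t))\big)_{x\in K_n\setminus L_n,\ y\in L_n},
\]
commute with simplicial operators. Put $J\beta=\int_{\Delta^n}\Ev_n^*\beta$ for $\beta\in A_n$. Stokes' formula and the shuffle decomposition of $\Delta^n\times\Delta^{n'}$ show that $J\colon C\to\Omega(\X)$ is a dga map, as in \cite{GTZ}.

\begin{prop}\label{converge_prop}
The map $J$ extends to a dga map $\hC\to\Omega(\X)$ whose pullback to each plot is continuous.
\end{prop}

\begin{proof}
Let $U$ be the domain of a plot and $U_0$ a small neighborhood of one of its points. For a form on $\Delta^n\times U$, sum the numbers $\frac1{\mathbf k!}\sup_{\Delta^n\times U_0}|\partial_u^{\mathbf k}a|$ over its coefficients $a$ and over $|\mathbf k|\le r$. This seminorm is submultiplicative, equals $1$ at $1$, and is not increased by simplicial operators.

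Choose an admissible $p$ that bounds it on the pullbacks of a single entry placed at one of the finitely many nondegenerate simplices. Then the seminorm of $\Ev_n^*\beta$ is at most $p(\beta)$, for all $n$ and all $\beta\in A_n$. Moreover, $\Ev_n^*$ kills $F^Q$ for $Q\ge\dim U$, since it kills the generators for reasons of degree. As $\Delta^n$ has volume $1/n!$, the $C^r$ seminorm of $Jc$ on $U_0$ is bounded by $\|c\|_{p,Q}$.
\end{proof}

Thus a smooth singular chain $z$ of $\X$ defines $J'z\in\hC'$ by $(J'z)(c)=\int_zJc$.

\section{The complex of bounded families}\label{s_families}

\subsection{Definition}
A \emph{family of degree $q$} is a simplicial linear map $\xi\colon A_\bullet\to\Omega(\Delta^\bullet)$ that lowers degrees by $q$. Let $\varpi$ multiply forms of degree $r$ by $(-1)^r$, and put
\[
\partial\xi=\varpi(\xi d-d\xi).
\]
We say that $\xi$ has \emph{type} $(p,Q)$ if both $\xi$ and $\partial\xi$ vanish on $F^Q$ and
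\begin{equation}\label{bounded_eq}
\|\xi(\beta)\|,\ \|\partial\xi(\beta)\|\le c\,p(\beta)\qquad(\beta\in A_n,\ n\ge0)
\end{equation}
for some constant $c$. The families that have some type form a chain complex $\mathcal W$. An extra factor $R^n$ in \eqref{bounded_eq} would give the same complex. Indeed, every pure tensor is a degeneracy of one satisfying \eqref{nS_eq}.

By Stokes' formula, $(\int\xi)(\beta)=\int_{\Delta^n}\xi(\beta)$ defines a chain map $\int\colon\mathcal W\to\hC'$.

A smooth chain $z$ of $\X$ defines the family $\xi_z(\beta)=\int_z\Ev_n^*\beta$, where the variables of $z$ are written last. The proof of Proposition \ref{converge_prop} shows that $\xi_z\in\mathcal W$. We have $\partial\xi_z=\xi_{\partial z}$ and $\int\xi_z=J'z$.

\begin{prop}\label{dupont_prop}
The map $\int\colon\mathcal W\to\hC'$ has a right inverse chain map $W$, and $W\circ\int$ is chain homotopic to the identity.
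\end{prop}

The proof is in Appendix \ref{s_dupont}.

\subsection{Evaluation along piecewise linear maps}\label{s_PL}
We shall need to evaluate a family at several unrelated points of $|K|$. Let $\Sigma$ be a compact convex polytope. Let $\Omega_{\rm ps}(\Sigma)$ consist of the forms that are smooth on the cells of some finite polyhedral subdivision and agree on common faces.

Let $\mathcal A(\Sigma)$ be the commutative dga generated over $\Omega_{\rm ps}(\Sigma)$ by symbols $\pi^*\beta$, where $\pi\colon\Sigma\to\Delta^k$ is piecewise linear (PL) and $\beta\in A_k$. The relations say that $\beta\mapsto\pi^*\beta$ is a dga map and that $(\theta\pi)^*\beta=\pi^*(\theta^*\beta)$. This construction is contravariant for PL maps.

\begin{lem}\label{PL_lem}
A family $\xi$ induces left $\Omega_{\rm ps}(\Sigma)$-linear maps $\xi\colon\mathcal A(\Sigma)\to\Omega_{\rm ps}(\Sigma)$, natural for PL maps, such that $\partial\xi=\varpi(\xi d-d\xi)$ still holds. If $\pi_i=\theta_i\pi$ on a cell, with $\pi$ affine, then on this cell
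\begin{equation}\label{PL_eq}
\xi(\pi_1^*\beta_1\cdots\pi_j^*\beta_j)=\pi^*\xi(\theta_1^*\beta_1\cdots\theta_j^*\beta_j).
\end{equation}
\end{lem}

\begin{proof}
Subdivide $\Sigma$ so that on each cell all coordinates of all $\pi_i$ are affine and pairwise comparable. On a cell, let $\pi_0$ list these functions in increasing order, without repetitions and without the constants $0$ and $1$. Then $\pi_i=\theta_i^0\pi_0$, which gives one factorization.

Given another factorization through $\pi$, let $\pi'$ list the coordinates of $\pi$ in the same way. Then $\pi=\theta\pi'$ and $\pi_0=\sigma\pi'$ for simplicial operators with $\theta_i\theta=\theta_i^0\sigma$. Since $\xi$ is simplicial, both factorizations give the same form in \eqref{PL_eq}. This independence implies agreement on common faces, compatibility with the relations, and naturality. The formula for $\partial\xi$ is checked cell by cell.
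\end{proof}

\section{Localization of bounded families}\label{s_local}

In this section we fix a type $(p,Q)$ and consider families of this type. Choose $\rho$ so large that $p$ vanishes on all forms that vanish on $M_\rho$ or $N_\rho$. Take the corresponding $\mathsf r$ and $\ve$ from Section \ref{s_retraction}. Let $c_0\ge1$ bound $p$ on the restrictions to $M$ and $N$ of the coordinate functions of $\R^D$ and their differentials. Finally, choose positive integers $m$ and $m'$ with
\begin{equation}\label{choices_eq}
\kappa:=\frac{4c_0\mu}{\sqrt m}\le\frac{\ve}{16\sqrt D},\qquad m\mid m',\qquad m'\ge\frac{2m\mu\rho}{\ve}.
\end{equation}
Note that $\rho$, and then $m$, may be taken as large as we wish.

\subsection{Bernstein interpolation}\label{s_bernstein}
For $\nu\in\Delta^n\cap\frac1m\mathbb Z^n$ and $t\in\Delta^n$, let $B_\nu(t)$ be the probability that, of $m$ independent uniform points of $I$, exactly $m\nu_j$ lie in $[0,t_j]$ for every $j$. These are the Bernstein polynomials. They satisfy $\sum_\nu B_\nu=1$ and
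\begin{equation}\label{bernstein_eq}
\theta^*B_\nu=\sum_{\theta\nu'=\nu}B_{\nu'},\qquad
\sum_\nu B_\nu(t)|\nu_j-t_j|\le\frac1{2\sqrt m},\qquad
\sum_\nu\Big|\frac{\partial B_\nu}{\partial t_j}\Big|\le2m.
\end{equation}
The middle inequality is the variance bound for the binomial distribution.

Let $V\subset|K|$ be the finite set of points $x(\nu)$ with all coordinates of $\nu$ in $\frac1{m'}\mathbb Z$. Put
\[
Y=M^{V\setminus|L|}\times N^{V\cap|L|},\qquad Z_n=\Delta^n\times X^n\times Y,
\]
and let $\ev\colon\X\to Y$ be restriction to $V$. For a subset $S$ of $K_n$ or of $|K|$, write $\widetilde S$ for its preimage in $\widetilde K_n$ or $|\widetilde K|$. The values of $\Phi$ and $\gamma$ give functions $g_x\colon X^n\to\R^D$ for $x\in\widetilde K_n$, and $g_v\colon Y\to\R^D$ for $v\in\widetilde V$. In particular, $g_x=f\circ g_{x'}$ for $x\in L_n$.

By \eqref{bernstein_eq}, a point $\mathbf y\in Y$ defines $P\mathbf y\in\mathscr V$ through
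\[
P\mathbf y(x(t))=\sum_\nu B_\nu(t)\,g_{x(\nu)}(\mathbf y).
\]
The interpolation errors are the following functions $Z_n\to\R^D$:
\[
u_x=g_x-P\mathbf y(x(t))\quad(x\in\widetilde K_n),\qquad u_v=g_v-P\mathbf y(v)\quad(v\in\widetilde V).
\]
Let $U=\{\mathbf y\in Y\mid P\mathbf y\in\mathscr O\}$. This is a finite-dimensional manifold, with the differentiable map $\mathsf i=\mathsf r\circ P\colon U\to\X$.

\begin{lem}\label{GY_lem}
The compact set $G_Y=\{\mathbf y\mid |g_v|\le\rho,\ |u_v|\le\ve\text{ for all }v\in\widetilde V\}$ lies in $U$.
\end{lem}

\begin{proof}
For $\mathbf y\in G_Y$, the partial derivatives of $P\mathbf y$ on each simplex are bounded by $2m\rho$. Round the coordinates of a point of a nondegenerate simplex down to multiples of $1/m'$. This gives a point $v\in\widetilde V$ and, by \eqref{choices_eq}, changes $P\mathbf y$ by at most $\ve$. So the value of $P\mathbf y$ at the original point is within $2\ve$ of $g_v$. Now apply $(*)$.
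\end{proof}

\subsection{A Koszul extension}
For $x\in\widetilde K_n\sqcup\widetilde V$ and $1\le i\le D$, adjoin to $\Omega(Z_n)$ variables $\eta_x^i$ of degree $-1$ and $w_x^i$ of degree $0$, with
\[
d\eta_x^i=u_x^i-w_x^i,\qquad dw_x^i=du_x^i.
\]
Let $\mathcal R_n$ consist of the series $\sum\beta_{\mathbf k,\mathbf j}\,w^{\mathbf k}\eta^{\mathbf j}$, with $\beta_{\mathbf k,\mathbf j}\in\Omega(Z_n)$, that converge absolutely in every continuous seminorm of $\Omega(Z_n)$ on the polydisc $|w_x^i|<2\kappa$. This is a simplicial Fr\'echet dga. Simplicial operators act on the indices in $\widetilde K_n$ and fix those in $\widetilde V$.

By nuclearity, $\Omega(Z_n)$ is the completed projective tensor product of the de Rham algebras of its factors \cite[Chapters 50, 51]{Treves}. So the tensor product of $\|\cdot\|$ on $\Omega(\Delta^n)$ and of $p$ on all other factors is a continuous seminorm $\|\cdot\|$ on $\Omega(Z_n)$. Extend it to $\mathcal R_n$ by
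\[
\Big\|\sum\beta_{\mathbf k,\mathbf j}w^{\mathbf k}\eta^{\mathbf j}\Big\|=\sum\|\beta_{\mathbf k,\mathbf j}\|\,\kappa^{|\mathbf k|+|\mathbf j|}.
\]
It is submultiplicative, and simplicial operators do not increase it. The polynomials with coefficients in the algebraic tensor product are dense in $\mathcal R_n$.

Let $Z_n^\rho\subset Z_n$ be the compact set on which $|g_x|\le\rho$ for all $x\in\widetilde K_n\sqcup\widetilde V$. Let $\mathcal F_n\subset\mathcal R_n$ be the ideal generated by the forms $\theta^*\beta$, where $\theta\colon\Delta^n\to\Delta^l$ is a simplicial operator and $\beta\in\Omega(Z_l)$ has degree greater than $l+Q+m'$. It is a simplicial dg ideal.

The next proposition is the main estimate. It says that a family of type $(p,Q)$ extends to $\mathcal R$, so that $u_x$ becomes cohomologous to the small element $w_x$.

\begin{prop}\label{Xi_prop}
To each family $\xi$ of type $(p,Q)$ one can attach, linearly in $\xi$, a functional $\Xi_\xi$ on $\Tot\mathcal R$ with the following properties.
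\begin{enumerate}
\item $\Xi_\xi\circ b=\Xi_{\partial\xi}$, and $\Xi_\xi=\int\xi$ on $C$.
\item There are constants $c,R$ with $|\Xi_\xi(\beta)|\le cR^n\|\beta\|/n!$ for all $n$ and $\beta\in\mathcal R_n$.
\item $\Xi_\xi$ kills $\mathcal F_n$, and it kills all elements that vanish near $Z_n^\rho$.
\item $\Xi_\xi(\alpha\cdot\sigma^*\beta)=(\int_{\Delta^n}\alpha)\,\Xi_\xi(\beta)$ for $\alpha\in\Omega(\Delta^n)$, $\beta\in\mathcal R_0$ and $\sigma\colon\Delta^n\to\Delta^0$.
\item For a smooth chain $z$ with $\xi_z$ of type $(p,Q)$, the functional $\Xi_{\xi_z}$ kills all multiples of the $\eta_x^i$. On $\Omega(Y)\subset\mathcal R_0$ it is integration over $\ev_*z$.
\end{enumerate}
\end{prop}

\subsection{Proof of Proposition \ref{Xi_prop}}\

\smallskip
\emph{Step 1: two staircases.}
Let $\phi,\psi\colon I\to I$ be the following PL maps, which fix all multiples of $1/m'$. On the first half of each interval $[j/m',(j+1)/m']$, the map $\phi$ has slope $2$ and $\psi$ is constant. On the second half the roles are exchanged. Then $|\phi-\psi|\le1/m$. Applied to each coordinate, $\phi$ and $\psi$ give self-maps of $\Delta^n$ that commute with simplicial operators and preserve integrals over $\Delta^n$.

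Define a simplicial dga map $\Psi$ from the algebraic tensor product in $\Omega(Z_n)$ to $\mathcal A(\Delta^n)$ as follows. It sends $\alpha\in\Omega(\Delta^n)$ to $\phi^*\alpha$ and $\beta\in A_n$ to $\psi^*\beta$. If $v=y(\nu)\in V$, with $y$ nondegenerate and $\nu$ an interior point, it sends a form $a$ in the factor $v$ of $Y$ to $\nu^*(a\text{ in the slot }y)$. Here $\nu$ is regarded as a constant map.

\smallskip
\emph{Step 2: short paths.}
Let $\pi_\nu\colon I\times\Delta^n\to\Delta^n$ be the PL map with coordinates
\[
\pi_\nu(s,t)_j=\operatorname{median}\big(\nu_j-s,\ \psi(t_j),\ \nu_j+s\big).
\]
It runs from $\nu$ at $s=0$ to $\psi(t)$ at $s=1$, and it is independent of $s$ when $s\ge\max_j|\psi(t_j)-\nu_j|$. Also $\pi_{\theta\nu}(s,\theta t)=\theta\pi_\nu(s,t)$. For $x\in\widetilde K_n$ put
\[
\zeta_x^i=\sum_\nu\phi^*B_\nu\cdot\pi_\nu^*g_x^i\ \in\mathcal A(I\times\Delta^n).
\]
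By \eqref{bernstein_eq}, $(1\times\theta)^*\zeta_x^i=\zeta_{\theta^*x}^i$. For $v=y(\nu_0)\in\widetilde V$, let $\zeta_v^i$ be the pullback of $\zeta_y^i$ along $(s,t)\mapsto(s,\nu_0)$. In all cases
\begin{equation}\label{ends_eq}
\zeta_x^i|_{s=1}-\zeta_x^i|_{s=0}=\Psi(u_x^i).
\end{equation}

\smallskip
\emph{Step 3: the functional.}
We treat $\eta_x^i$ and $w_x^i$ as the fiber integrals over $I$ of $\hat\eta_x^i=\zeta_x^i$ and $\hat w_x^i=d\zeta_x^i$. Let $\sx_1,\dots,\sx_k$ be among these variables and let $\beta$ be an algebraic tensor in $\Omega(Z_n)$. Put
\[
\omega=\hat\sx_1\cdots\hat\sx_k\cdot\Psi\beta\in\mathcal A(I^k\times\Delta^n),
\]
where $\hat\sx_l$ uses the $l$-th coordinate $s_l$ of $I^k$. Define
\[
\Xi_\xi(\sx_1\cdots\sx_k\,\beta)=(-1)^\epsilon\int_{I^k\times\Delta^n}\xi(\omega),\qquad \epsilon=\sum_l(k-l)\deg\sx_l.
\]
The sign is the one in Fubini's formula for a product of fiber integrals, so the definition is graded symmetric in the $\sx_l$. For a degenerate element the integrand is pulled back from a polytope of smaller dimension, and the integral vanishes.

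By \eqref{ends_eq} and the Leibniz rule,
\[
\Xi_\xi\big(d(\sx_1\cdots\sx_k\beta)\big)=(-1)^{\epsilon+k}\Big(\int_{I^k\times\Delta^n}\xi(d\omega)-\int_{\partial I^k\times\Delta^n}\xi(\omega)\Big).
\]
The alternating sum of the faces $d_j$ contributes $-(-1)^\epsilon\int_{I^k\times\partial\Delta^n}\xi(\omega)$. Stokes' formula now gives
\[
\Xi_\xi\big(b(\sx_1\cdots\sx_k\beta)\big)=(-1)^{\epsilon+k+n}\int_{I^k\times\Delta^n}(\xi d-d\xi)(\omega)=\Xi_{\partial\xi}(\sx_1\cdots\sx_k\beta).
\]
For $\beta\in A_n$ we have $\Xi_\xi(\beta)=\int_{\Delta^n}\psi^*\xi(\beta)=(\int\xi)(\beta)$. This proves (1) for polynomials. Property (4) is Fubini's theorem.

For $\xi_z$, the form $\xi_z(\omega)$ is the integral over $z$ of a product of ordinary forms. If $\sx_l$ is an $\eta$-variable, then its factor is a function and no other factor depends on $s_l$. So $ds_l$ does not occur, and the integral over $I^k\times\Delta^n$ is zero. This proves the first part of (5), and the second part is immediate from the definition of $\Psi$.

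\smallskip
\emph{Step 4: the estimate.}
Let $\beta=\alpha\beta_0$, with $\alpha\in\Omega(\Delta^n)$ and $\beta_0$ a tensor on $X^n\times Y$. Write each $\zeta_x^i$ as a pullback from a nondegenerate simplex, which has at most $\mu$ coordinates. Then $\hat\sx_l$ is a sum over $\nu$ of terms of at most two of the three kinds
\[
\phi^*B_\nu\cdot\pi_\nu^*g,\qquad\phi^*B_\nu\cdot\pi_\nu^*dg,\qquad\phi^*dB_\nu\cdot\pi_\nu^*g.
\]
There are at most $2^k$ ways to choose a kind for each $l$. Fix one. If it contributes, then at most $n$ factors are of the third kind.

We measure a form at a point by the sum of the absolute values of its coefficients. Then $\phi^*\alpha$ is bounded by $2^n\|\alpha\|$. The factor to which $\xi$ is applied is computed by \eqref{PL_eq}, with $\pi=\pi_0$ as in the proof of Lemma \ref{PL_lem}. Each coordinate of $\pi_0$ is a constant, $\pm s_l$ plus a constant, or $2t_j$ plus a constant. By \eqref{bounded_eq}, this factor contributes a form bounded by $2^nc\,p(\beta_0)c_0^k$.

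This form involves $ds_l$ only where $s_l\le\max_j|\psi(t_j)-\nu_j|$, the maximum being taken over the at most $\mu$ coordinates that belong to $\sx_l$. Integrate over $s_l$ and sum over the $l$-th index $\nu$. By \eqref{bernstein_eq}, a factor of the first or second kind then contributes at most
\[
\sum_\nu B_\nu(\phi t)\max_j|\psi(t_j)-\nu_j|\le\mu\Big(\frac1{2\sqrt m}+\frac1m\Big)\le\frac{2\mu}{\sqrt m}.
\]
A factor of the third kind contributes at most $4m\mu=2m^{3/2}\cdot2\mu/\sqrt m$. Integrating over $\Delta^n$, we obtain
\[
|\Xi_\xi(\sx_1\cdots\sx_k\,\alpha\beta_0)|\le\frac{c\,(8m^{3/2})^n}{n!}\,\|\alpha\|\,p(\beta_0)\,\kappa^k.
\]
This is (2). Hence $\Xi_\xi$ extends continuously to each $\mathcal R_n$, and (1), (4) and (5) persist.

\smallskip
\emph{Step 5: vanishing.}
An element that vanishes near $Z_n^\rho$ is a multiple of $1-\prod_x\chi(g_x)$, where $\chi$ is a cutoff function equal to $1$ on the ball of radius $\rho$ and supported in a slightly larger ball. This function has seminorm zero by the choice of $\rho$. So (2) gives the second part of (3).

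For the first part, consider a multiple of $\theta^*(\alpha\beta_0)$. Here $\alpha\in\Omega(\Delta^l)$, $\beta_0$ is a tensor on $X^l\times Y$, and $\deg\alpha+\deg\beta_0>l+Q+m'$. Work on a small cell, on which each $t_j$ stays in one of the half-intervals of Step 1. Suppose that $l_1$ coordinates of $\phi\theta$ are nonconstant there. If $\deg\alpha>l_1$, then $(\phi\theta)^*\alpha=0$.

Otherwise, note that at most $l-l_1$ coordinates of $\psi\theta$ are nonconstant, and that the remaining ones are multiples of $1/m'$. So on this cell $\Psi(\theta^*\beta_0)$ is the pullback of an element $\beta_1\in A_{l'}$ with $l'\le l-l_1+m'$. Its degree exceeds $l'+Q$, so $\beta_1\in F^Q$. As $F^Q$ is a simplicial ideal, the integrand vanishes by \eqref{PL_eq}. \qed

\subsection{The current on $U$}
Choose a smooth function $\chi$ on $\R^D$ with $\chi(u)=0$ for $|u|\le\ve/2$ and $\chi(u)=1$ for $|u|\ge\ve$. For $x\in\widetilde K_n\sqcup\widetilde V$ put
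\[
\vartheta_x=\chi(u_x)\,\frac{\sum_i(u_x^i-w_x^i)\,\eta_x^i}{\sum_i(u_x^i-w_x^i)^2}.
\]
Suppose $|u_x|\ge\ve/2$ and $w_x$ lies in the complex polydisc of radius $2\kappa$. Then $|w_x|\le|u_x|/4$ by \eqref{choices_eq}, so the denominator has modulus at least $\frac7{16}|u_x|^2$. By Cauchy's estimates, $\vartheta_x\in\mathcal R_n$. Since $u_x^i-w_x^i=d\eta_x^i$ is closed,
\begin{equation}\label{theta_eq}
d\vartheta_x=1\quad\text{where }|u_x|>\ve.
\end{equation}
We have $\theta^*\vartheta_x=\vartheta_{\theta^*x}$, so $\|\vartheta_x\|$ and $\|d\vartheta_x\|$ are bounded independently of $n$ and $x$.

For a set $T$ of indices put
\[
e_T=\prod_{x\in T}(1-d\vartheta_x),\qquad
\vartheta_T=\int_0^1\sum_{x\in T}\vartheta_x\prod_{y\in T\setminus\{x\}}(1-\tau\,d\vartheta_y)\,d\tau.
\]
Then $e_T=1-d\vartheta_T$. Both $\|e_T\|$ and $\|\vartheta_T\|$ are at most $c_1^{|T|}$ for a constant $c_1$.

For $S\subset K_n$ define the compact set
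\[
G_{n,S}=\{\text{points of }Z_n^\rho\text{ with }|u_x|\le\ve\text{ for all }x\in\widetilde S\sqcup\widetilde V\}.
\]
A simplicial operator $\theta\colon\Delta^l\to\Delta^n$ maps $G_{l,\theta^*S}$ into $G_{n,S}$. Let $\mathcal N_n\subset\mathcal R_n$ be the simplicial dg ideal of elements that vanish near $G_{n,\emptyset}$, and put
\[
\Lambda_\xi(\beta)=\Xi_\xi(e_{\widetilde V}\beta).
\]
Then $\Lambda_\xi\circ b=\Lambda_{\partial\xi}$. By \eqref{theta_eq} and Proposition \ref{Xi_prop}(3), $\Lambda_\xi$ kills $\mathcal N$.

Let $\Gamma_\xi$ be the restriction of $\Lambda_\xi$ to $\Omega(Y)\subset\mathcal R_0$. It is a current supported in $G_Y$. By Lemma \ref{GY_lem}, it is a compactly supported current on $U$, and
\begin{equation}\label{Gamma_eq}
\Gamma_\xi\circ d=\Gamma_{\partial\xi},\qquad\Gamma_{\xi_z}=\ev_*z.
\end{equation}
The second identity follows from parts (1) and (5) of Proposition \ref{Xi_prop}, because $d\vartheta_{\widetilde V}\cdot\beta=d(\vartheta_{\widetilde V}\beta)+\vartheta_{\widetilde V}d\beta$.

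\subsection{Excision}\label{s_excision}
We must also remove the regions $|u_x|>\ve$ for $x\in\widetilde K_n$. We cannot multiply by $e_{\widetilde K_n}$: these elements are not compatible with faces, and their norms may grow faster than exponentially in $n$. Instead we keep track of supports. Put
\[
\mathcal T_n=\bigoplus_{S\subset K_n}\mathcal R_n/\mathcal N_n,\qquad
\mathcal G_n=\bigoplus_{S\subset K_n}\{\text{germs of forms on $Z_n$ along }G_{n,S}\}.
\]
These are simplicial complexes of vector spaces, in which $\theta^*$ maps the summand $S$ to the summand $\theta^*S$. We apply $\Lambda_\xi$ to $\Tot\mathcal T$ by adding over the summands.

Let $\Theta$ be multiplication by $(-1)^n\vartheta_{\widetilde S}$ on the summand $S$ of $\mathcal T_n$. It commutes with degeneracies up to sign, so it acts on $\Tot\mathcal T$. The chain map $\Pi=1-b\Theta-\Theta b$ equals $e+e'$, where on that summand
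\begin{equation}\label{Pi_eq}
e\beta=e_{\widetilde S}\,\beta,\qquad
e'\beta=\sum_j(-1)^j\big(\vartheta_{\widetilde{d_jS}}-d_j\vartheta_{\widetilde S}\big)\,d_j\beta.
\end{equation}

\begin{lem}\label{excision_lem}
Let $\xi$ be a cycle of degree $q$, and let $\ell=Q+m'+|q|+1$. There is a functional $\bar\Lambda$ on $(\Tot\mathcal G)^q$ such that $\bar\Lambda\circ b=0$ and $\bar\Lambda(\text{germ of }\beta)=\Lambda_\xi\Pi^\ell\beta$ for every form $\beta\in\Omega(Z_n)$ of degree $n+q$, placed in any summand.
\end{lem}

\begin{proof}
Every germ extends to a form on $Z_n$, and $\Lambda_\xi\Pi^\ell b=0$. So it suffices to show that $\Lambda_\xi\Pi^\ell\beta=0$ when $\beta$ lies in the summand $S$ and vanishes near $G_{n,S}$.

Let $\mathcal I\subset\mathcal T$ consist of the elements whose component in each summand $S$ vanishes near $G_{n,S}$. It is preserved by $e'$, and $e\mathcal I=0$ by \eqref{theta_eq}. So $\Pi^\ell\beta=(e')^\ell\beta$. This is a sum of multiples of $\ell$-fold faces of $\beta$. Such a face is a form on $Z_{n-\ell}$ of degree $n+q>(n-\ell)+Q+m'$. It lies in $\mathcal F$, which $\Lambda_\xi$ kills.
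\end{proof}

\section{Quasi-isomorphism results for $J$}\label{s_quasi}

We first prove the homological form of the main theorem.

\begin{thm}\label{dual_thm}
The map $J'$ from the smooth singular chains of $\X$ to $\hC'$ is a quasi-isomorphism.
\end{thm}

We use de Rham's theorem that the compactly supported currents on a manifold compute its real homology \cite[Chapter IV]{deRham}.

\subsection{Injectivity}\label{s_injective}
Let $z$ be a smooth cycle such that $J'z$ is a boundary. By Proposition \ref{dupont_prop}, $\xi_z=\partial\xi$ for some $\xi\in\mathcal W$. Apply Section \ref{s_local} to a type of $\xi$.

The maps $g$ that occur in $z$ are uniformly bounded and uniformly Lipschitz on each simplex. So we can take $\rho$, and then $m$, so large that all of them satisfy $|g|\le\rho$ and $|g-P\,\ev(g)|\le\ve$. Then $\ev_*z$ is a cycle in $U$. By $(*)$, the formula $\mathsf r\big((1-\tau)g+\tau P\,\ev(g)\big)$ defines a smooth homotopy, so $z$ is homologous to $\mathsf i_*\ev_*z$.

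By \eqref{Gamma_eq}, $\ev_*z$ is the boundary of the compactly supported current $\Gamma_\xi$ on $U$. Hence $\ev_*z$ is null-homologous in $U$, and $z$ is null-homologous in $\X$.

The same homotopy shows that every homology class of $\X$ comes from one of countably many manifolds $U$. So the homology of $\X$ has countable dimension.

\subsection{Surjectivity}
By Proposition \ref{dupont_prop}, every cycle of $\hC'$ has the form $\int\xi$ for a cycle $\xi\in\mathcal W$. Apply Section \ref{s_local} to a type of $\xi$.

\begin{prop}\label{straight_prop}
The cycles $\int\xi$ and $\Gamma_\xi\circ\mathsf i^*\circ J$ are homologous in $\hC'$.
\end{prop}

This implies surjectivity. Indeed, $\mathsf i^*J\colon\hC\to\Omega(U)$ is continuous by Proposition \ref{converge_prop}, so its transpose maps compactly supported currents to $\hC'$. The closed current $\Gamma_\xi$ is homologous to a smooth singular cycle $z$ of $U$. Hence $\int\xi$ is homologous to $J'\mathsf i_*z$.

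\begin{proof}[Proof of Proposition \ref{straight_prop}]
Let $q$ be the degree of $\xi$. We omit the subscript $\xi$.

\smallskip
\emph{Step 1: the straightening homotopy.}
For $\tau\in I$ and $x\in\widetilde K_n$, put $g_x^\tau=g_x-\tau u_x$. Define
\[
H_x=\begin{cases}
r_M\Big(g_x^\tau+\sum_{y\in L_n}E_{x,y}(t)\,\mathsf h(g_y^\tau,g_{y'}^\tau)\Big),&x\in K_n\setminus L_n,\\[2pt]
r_N(g_{x'}^\tau),&x\in L_n.
\end{cases}
\]
By the choices of Section \ref{s_retraction}, $H_x$ is defined near $I\times G_{n,\{x\}}\subset I\times Z_n$. For $x\in L_n$, the first formula gives $f\circ H_x$ there. So these germs commute with simplicial operators in the same way as the projections of $X^n$ onto its factors. At $\tau=0$ they are those projections. At $\tau=1$ we have $H_x=\mathsf i(\mathbf y)(x(t))$.

Send a pure tensor with support $S$ to $H^*\beta=\prod_{x\in S}H_x^*a_x$ in the summand $S$. Restricting to $\tau=0,1$ gives chain maps $H_0^*,H_1^*\colon C\to\Tot\mathcal G$. The operator $\mathcal H\beta=(-1)^n\int_IH^*\beta$ satisfies $b\mathcal H+\mathcal Hb=H_1^*-H_0^*$.

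Both end maps lift to chain maps $\iota,\jmath\colon C\to\Tot\mathcal T$. For a pure tensor $\beta$ with support $S$, let $\iota\beta$ be $\beta$ in the summand $S$. Let $\jmath\beta$ be the form $(\Ev_n\circ(1\times\mathsf i))^*\beta$ on $\Delta^n\times U$, in the same summand. By Lemma \ref{GY_lem}, it is defined near $G_{n,\emptyset}$. Proposition \ref{Xi_prop}(4) gives
\[
\Lambda\jmath=\Gamma\circ\mathsf i^*\circ J.
\]

\smallskip
\emph{Step 2: the primitive.}
Take $\ell$ and $\bar\Lambda$ from Lemma \ref{excision_lem}. Put $\Theta_\ell=\Theta(1+\Pi+\dots+\Pi^{\ell-1})$, and put $\lambda_0(\beta)=(-1)^n\Xi(\vartheta_{\widetilde V}\beta)$ for $\beta\in A_n$. The functionals $\Xi$, $\Lambda$ and $\bar\Lambda$ vanish on the image of $b$. Therefore, on $C^q$,
\begin{align*}
\textstyle\int\xi-\Lambda\iota&=\lambda_0\,b,&
\Lambda\iota-\bar\Lambda H_0^*&=\Lambda\Theta_\ell\iota\,b,\\
\bar\Lambda H_0^*-\bar\Lambda H_1^*&=-\bar\Lambda\mathcal H\,b,&
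\bar\Lambda H_1^*-\Lambda\jmath&=-\Lambda\Theta_\ell\jmath\,b.
\end{align*}
Adding these identities gives
\[
{\textstyle\int}\xi-\Gamma\circ\mathsf i^*\circ J=\lambda\circ b,\qquad
\lambda=\lambda_0+\Lambda\Theta_\ell(\iota-\jmath)-\bar\Lambda\mathcal H.
\]
It remains to show that $\lambda$ satisfies the conditions of Lemma \ref{criterion_lem}.

\smallskip
\emph{Step 3: the growth of $\lambda$.}
For each nondegenerate $y\in K_k$, choose a compactly supported function $\chi_y$ on $Z_k$ that equals $1$ near $G_{k,\{y\}}$, such that $H_y$ is defined near $I\times\operatorname{supp}\chi_y$. For $x=\sigma^*y$, represent the germ $H_x^*a$ by the global form
\[
\sigma^*(\chi_yH_y^*a)=a'(\tau)+d\tau\,a''(\tau).
\]
There are finitely many $y$, and $\sigma^*$ does not increase seminorms. So there are continuous seminorms $p'$, independent of $n$ and $x$, with $\|a'(\tau)\|+\|a''(\tau)\|\le p'(a)$ for all $\tau$.

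By submultiplicativity, for a pure tensor $\beta$ with support $S$, the germ $\mathcal H\beta$ has a representative of seminorm at most $\prod_{x\in S}p'(a_x)$. After enlarging $p'$, the same holds for $\iota\beta$. It holds for $\jmath\beta$ as well, by the same argument with a cutoff function on $U$.

Measure elements of $\mathcal T_n$ by the sum of the seminorms of representatives of their components. By \eqref{Pi_eq}, on the summand $S$ of $\mathcal T_n$ the operators $\Theta$ and $\Pi$ have norm at most $(2n+3)c_1^{2|S|}$. They lower $n$ by at most one and do not increase $|S|$. At most $\ell$ of them are applied, and $\ell$ does not depend on $\beta$. For $n'\ge n-\ell$ we have $1/n'!\le(n+1)^\ell/n!$. Proposition \ref{Xi_prop}(2) therefore gives
\[
|\lambda(\beta)|\le\frac{c\,R^{n+|S|}}{n!}\prod_{x\in S}p'(a_x)
\]
for suitable constants $c$ and $R$.

\smallskip
\emph{Step 4: $\lambda$ vanishes on $F^{Q+m'+1}$.}
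A pure tensor in this ideal is $\pm\beta''\cdot\sigma^*\beta'$. Here $\sigma\colon\Delta^n\to\Delta^l$ is a projection, the two factors are pure with disjoint supports, and $\deg\beta'>l+Q+m'+1$. The representatives of Step 3 factor in the same way. So the representatives of $\iota\beta$ and $\jmath\beta$ lie in $\mathcal F$. For each $\tau$, so does the coefficient of $d\tau$ in the representative of $H^*\beta$.

The ideal $\mathcal F$ is preserved by $\Theta$ and $\Pi$, and it is killed by the continuous functionals $\Xi$ and $\Lambda$. Hence $\lambda(\beta)=0$.
\end{proof}

This completes the proof of Theorem \ref{dual_thm}.

\subsection{Passage to cohomology}

\begin{thm}[Theorem \ref{main_thm}]\label{quasi_thm}
The dga map $J\colon\hC\to\Omega(\X)$ is a quasi-isomorphism.
\end{thm}

\begin{proof}
A complex of Fr\'echet spaces is exact if its continuous dual is exact. Indeed, in that case each transposed differential has weak-$*$ closed range. Each differential then has closed range by the closed range theorem \cite[IV.7.7]{Schaefer}. This range is dense in the kernel of the next differential by the Hahn--Banach theorem.

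For each $q$, choose a set $\mathcal B_q$ of smooth cycles that represent a basis of $H_q(\X;\R)$. It is countable by Section \ref{s_injective}. Integration over these cycles gives cochain maps
\[
\hC^q\xrightarrow{\ J\ }\Omega^q(\X)\longrightarrow\R^{\mathcal B_q},
\]
where the last complex has zero differential. The composite is a continuous map of Fr\'echet complexes. Its transpose is the restriction of $J'$ to the span of the chosen cycles, which is a quasi-isomorphism by Theorem \ref{dual_thm}. Applying the first paragraph to the mapping cone shows that the composite is a quasi-isomorphism. The second map is a quasi-isomorphism by Lemma \ref{derham_lem}. Hence so is $J$.
\end{proof}

\subsection{Proof of Theorem \ref{cases_thm}}\label{s_cases}\

\smallskip
(1) Let $K$ be the $2$-simplex with the edges $t_1=0$ and $t_2=1$ collapsed to a point, and let $L$ be the image of the edge $t_1=t_2$. The $n$-simplices of $K$ are the base point and the maps $t\mapsto(t_i,t_j)$ for $1\le i\le j\le n$. The base point and the maps with $i=j$ form $L_n$. So $A_n=\Omega(N)^{\otimes(n+1)}\otimes\Omega(M)^{\otimes\binom n2}$.

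The smooth map
\[
(t_1,t_2)\longmapsto1+(1-t_2)\,\frac{e^{2\pi it_1}-1}{1-t_1}
\]
sweeps out $\mathbb D$ by the chords through $1$. It induces a homeomorphism $|K|\to\mathbb D$ that equals $e^{2\pi it}$ on $|L|$. Composition with it gives a differentiable map $\X_{\mathbb D}\to\X$. By Lemma \ref{derham_lem}, this map induces an isomorphism on de Rham cohomology. Now apply Theorem \ref{quasi_thm}.

\smallskip
(2) Take $M$ to be a point in (1). Then $\X_{\mathbb D}=LN$, and $C$ is the usual normalized Hochschild complex. A nondegenerate pure tensor $a_0\otimes\dots\otimes a_n$ of total degree $q$, with $g$ functions among $a_1,\dots,a_n$, has excess
\[
\deg a_0+\sum_{i\ge1}\max(\deg a_i-1,0)=q+g.
\]
So $\hC$ is the complex described in the introduction, and $J$ extends \eqref{chen_eq}.

Connes' operator $B$ has $n+1$ terms and lowers the excess by at most one, so it is continuous. With the appropriate sign convention, Chen's map intertwines $B$ with the operator $\mathcal D$ that pulls back a form along the rotation action $S^1\times LN\to LN$ and integrates over $S^1$. The complex $(\Omega(LN)[[u]],d+u\mathcal D)$, with $\deg u=2$, computes $H^\bullet_{S^1}(LN;\R)$. For these two facts see \cite[Sections 1 and 2]{GJP}. By continuity, $J$ induces a cochain map $\hC[[u]]\to\Omega(LN)[[u]]$. Its cone is complete for the $u$-adic filtration and has acyclic graded pieces, so it is acyclic.

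\smallskip
(3) Take $K$ to be the $1$-simplex, $L$ its boundary and $N=N_0\sqcup N_1$. The characteristic functions of $N_0$ at the first vertex and of $N_1$ at the second give an idempotent cocycle in $C^0$. It splits off the completed two-sided bar construction from $\hC$. Its image under $J$ splits off the forms on the space of paths from $N_0$ to $N_1$, which is the homotopy fiber product.

\smallskip
(4) Take $N_0$ and $N_1$ in (3) to be the base point. A function on $\pi_1(M)$ is a closed $0$-form on the based loop space, so it equals $Jc$ for a cocycle $c\in\hC^0$. The map $J$ kills the components of $c$ of positive excess. The component of excess $0$ is a series of tensors of $1$-forms. \qed

\appendix
\section{Dupont's contraction}\label{s_dupont}

\subsection{The operators}
Let $\tau_0,\dots,\tau_n$ be the barycentric coordinates of $\Delta^n$, so that $\|\tau_i\|\le1$ and $\|d\tau_i\|\le2$. The Whitney form of a $k$-dimensional face $F=(i_0<\dots<i_k)$ is
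\[
\omega_F=\pm k!\sum_j(-1)^j\tau_{i_j}\,d\tau_{i_0}\cdots\widehat{d\tau_{i_j}}\cdots d\tau_{i_k},
\]
with the sign chosen so that $\int_F\omega_F=1$. Let $h^i$ be the Poincar\'e operator of the radial contraction to the $i$-th vertex.

We use the following result of Dupont \cite{Dupont}; see also \cite[Section 3]{Getzler}. Integration over faces, and the map that sends the elementary cochain of $F$ to $\omega_F$, are simplicial cochain maps between $\Omega(\Delta^\bullet)$ and the normalized cochains of $\Delta^\bullet$. Their composite on cochains is the identity. For suitable signs, the operator
\[
\mathsf s=\sum_{F}\pm\,\omega_F\,h^{i_k}\cdots h^{i_0}
\]
is simplicial and satisfies
\begin{equation}\label{dupont_eq}
\sum_F\Big(\int_F\alpha\Big)\omega_F-\alpha=(d\mathsf s+\mathsf sd)\alpha.
\end{equation}
The identities stated in \cite{Getzler} for polynomial forms extend to smooth forms by continuity.

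\subsection{The bounds}
We have $\|\omega_F\|\le(k+1)!\,2^k$ and $\sum_F2^{\dim F}\le3^{n+1}$.

For an $r$-form $\alpha$, let $|\alpha|_*$ be the supremum of $|\alpha_t(v_1,\dots,v_r)|$ over $t\in\Delta^n$ and over vectors $v_j$ that are differences of points of $\Delta^n$. The coordinate vectors are such differences, so $\|\alpha\|\le2^n|\alpha|_*$.

Conversely, $dt_{j_1}\cdots dt_{j_r}$ is the product of the forms $d(t_{j_a}-t_{j_{a-1}})$, where $t_{j_0}=0$. These are the differentials of sums of disjoint sets of barycentric coordinates. Each $v_j$ has barycentric $\ell^1$ norm at most $2$. Hence $|\alpha|_*\le2^n\|\alpha\|$.

If $\mathsf v_i$ is the $i$-th vertex, then
\[
(h^i\alpha)_t(v_2,\dots,v_r)=\int_0^1s^{r-1}\alpha_{\mathsf v_i+s(t-\mathsf v_i)}(t-\mathsf v_i,v_2,\dots,v_r)\,ds.
\]
So $|h^i\alpha|_*\le|\alpha|_*/r$, and $|h^{i_k}\cdots h^{i_0}\alpha|_*\le|\alpha|_*/(k+1)!$. The factorials cancel, and we get
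\begin{equation}\label{s_bound_eq}
\|\mathsf s\alpha\|\le3\cdot12^n\|\alpha\|.
\end{equation}

\subsection{Proof of Proposition \ref{dupont_prop}}
For $\lambda\in\hC'$ and $\beta\in A_n$ put
\[
(W\lambda)(\beta)=\sum_F\lambda(F^*\beta)\,\omega_F.
\]
Since $\lambda$ vanishes on degenerate elements, $W\lambda$ is a family. We have $\int W\lambda=\lambda$ and $\partial W\lambda=W\partial\lambda$.

Suppose that $\lambda$ is bounded by $c\|\cdot\|_{p,Q}$. Then $W\lambda$ kills $F^Q$, and
\[
\|(W\lambda)(\beta)\|\le\sum_F\frac{c\,p(\beta)}{k!}(k+1)!\,2^k\le c(n+1)3^{n+1}p(\beta),
\]
where $k=\dim F$. The same applies to $\partial\lambda$, so $W\lambda\in\mathcal W$.

For $\xi\in\mathcal W$ put $\mathcal S\xi=\varpi\mathsf s\,\xi$. By \eqref{dupont_eq}, $\partial\mathcal S\xi+\mathcal S\partial\xi=W\!\int\xi-\xi$. By \eqref{s_bound_eq}, the families $\mathcal S\xi$ and $\mathcal S\partial\xi$ satisfy the bound in \eqref{bounded_eq} up to a factor $R^n$, and they kill any $F^Q$ that $\xi$ and $\partial\xi$ kill. The homotopy formula then gives the same conclusions for $\partial\mathcal S\xi$, after enlarging $p$ and $Q$. Hence $\mathcal S\xi\in\mathcal W$. \qed

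\begin{thebibliography}{99}

\bibitem{Chen75} K.-T. Chen, \emph{Iterated integrals, fundamental groups and covering spaces}, Trans. Amer. Math. Soc. 206 (1975), 83--98.

\bibitem{Chen77} K.-T. Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. 83 (1977), 831--879.

\bibitem{CHL} J. Chuang, J. Holstein and A. Lazarev, \emph{Maurer--Cartan moduli and theorems of Riemann--Hilbert type}, Appl. Categ. Structures 29 (2021).

\bibitem{Connes} A. Connes, \emph{Entire cyclic cohomology of Banach algebras and characters of $\theta$-summable Fredholm modules}, K-Theory 1 (1988), 519--548.

\bibitem{deRham} G. de Rham, \emph{Differentiable manifolds}, Springer, 1984.

\bibitem{Dupont} J. L. Dupont, \emph{Simplicial de Rham cohomology and characteristic classes of flat bundles}, Topology 15 (1976), 233--245.

\bibitem{Getzler} E. Getzler, \emph{Lie theory for nilpotent $L_\infty$-algebras}, Ann. of Math. 170 (2009), 271--301.

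\bibitem{GJ} E. Getzler and J. D. S. Jones, \emph{Operads, homotopy algebra and iterated integrals for double loop spaces}, arXiv:hep-th/9403055.

\bibitem{GJP} E. Getzler, J. D. S. Jones and S. Petrack, \emph{Differential forms on loop spaces and the cyclic bar complex}, Topology 30 (1991), 339--371.

\bibitem{GTZ} G. Ginot, T. Tradler and M. Zeinalian, \emph{A Chen model for mapping spaces and the surface product}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 811--881.

\bibitem{GHLR} A. Guan, J. Holstein, A. Lazarev and K. Rasmussen, \emph{Hochschild cohomology of the second kind: Koszul duality and Morita invariance}, arXiv:2312.16645.

\bibitem{GL} B. G\"uneysu and M. Ludewig, \emph{The Chern character of $\vartheta$-summable Fredholm modules over dg algebras and localization on loop space}, arXiv:1901.04721.

\bibitem{Hain98} R. Hain, \emph{The Hodge de Rham theory of relative Malcev completion}, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998), 47--92.

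\bibitem{Hain01} R. Hain, \emph{Iterated integrals and algebraic cycles: examples and prospects}, arXiv:math/0109204.

\bibitem{Miller} C. Miller, \emph{Exponential iterated integrals and the relative solvable completion of the fundamental group of a manifold}, arXiv:math/0202237.

\bibitem{Palais} R. S. Palais, \emph{Homotopy theory of infinite dimensional manifolds}, Topology 5 (1966), 1--16.

\bibitem{PT} F. Patras and J.-C. Thomas, \emph{Cochain algebras of mapping spaces and finite group actions}, Topology Appl. 128 (2003), 189--207.

\bibitem{Pir} T. Pirashvili, \emph{Hodge decomposition for higher order Hochschild homology}, Ann. Sci. \'Ec. Norm. Sup\'er. 33 (2000), 151--179.

\bibitem{Riv} M. Rivera, \emph{An algebraic model for the free loop space}, arXiv:2210.10096.

\bibitem{RW} M. Rivera and Y. Wang, \emph{Comparing dg category models for path spaces via $A_\infty$-functors}, arXiv:2510.01080.

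\bibitem{RZ} M. Rivera and M. Zeinalian, \emph{Cubical rigidification, the cobar construction, and the based loop space}, arXiv:1612.04801.

\bibitem{Schaefer} H. H. Schaefer, \emph{Topological vector spaces}, Springer, 1971.

\bibitem{Treves} F. Tr\`eves, \emph{Topological vector spaces, distributions and kernels}, Academic Press, 1967.

\bibitem{Wang} Y. Wang, \emph{Loop spaces, cyclic homology, and the $A_\infty$ algebra of a Lagrangian submanifold}, Ph.D. thesis, Stony Brook University, 2023.

\bibitem{WY} Y. Wang and H. Yuan, \emph{Open-closed Hochschild homology and the relative disk mapping space}, arXiv preprint, November 2025.

\end{thebibliography}

\end{document}
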